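\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{result}{Result}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[No dense packing by large Lee spheres]{No dense packing by large Lee spheres,\\ or by the unit ball of any subspace of $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that packings of $\Z^n$ by Lee spheres of radius $r$ with $r/n\to\infty$, and packings of $\R^n$ by translates of a cross-polytope, have density at most $(\sqrt2\,e/\pi^{3/2}+o(1))^n=2^{-(0.5345\ldots+o(1))n}$. The previous exponent, $0.428\ldots$, goes back to Rankin. The bound holds for the unit ball of every $n$-dimensional subspace of $L_1$. It follows from a single inequality: in any such norm, a set with one point per unit volume has minimum distance at most $1/\pi+o(1)$ times the expected norm of a standard Gaussian vector. In the Euclidean case this gives a short proof of the recent sphere packing bound $2^{-(0.6044\ldots+o(1))n}$. We also obtain new bounds for $\ell_p$-balls with $1\le p<2$, for simplices, and for abelian Cayley graphs without short relations.
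\end{abstract}
\keywords{Lee sphere; Golomb-Welch conjecture; Cross-polytope; Packing density; Abelian Cayley graph.}
\subjclass{52C17, 11H31, 94B65, 05C25}
\maketitle

\section{Introduction}
For $x\in\R^n$ put $\|x\|_1=\sum_i|x_i|$. The \emph{Lee distance} of $x,y\in\Z^n$ is $\|x-y\|_1$, and the \emph{Lee sphere} of radius $r$ is
\[S(n,r)=\{x\in\Z^n:\|x\|_1\le r\}.\]
For a discrete set $C\subset\R^n$ we write
\[\dens(C)=\limsup_{R\to\infty}\frac{|C\cap[-R,R]^n|}{(2R)^n}.\]
A set $C\subset\Z^n$ gives a \emph{packing} by Lee spheres if the sets $S(n,r)+c$ with $c\in C$ are disjoint, that is, if $C$ has minimum distance at least $2r+1$. The \emph{density} of the packing is $|S(n,r)|\dens(C)$. Let $\delta(n,r)$ be the supremum of these densities. We never assume that $C$ is a lattice or is periodic.

The continuous counterpart of $S(n,r)$ is the \emph{cross-polytope} $O_n=\{x\in\R^n:\|x\|_1\le1\}$. For a convex body $K$, let $\delta_T(K)$ be the supremum of the densities of packings by translates of $K$. For fixed $n$, the number $\delta(n,r)$ tends to $\delta_T(O_n)$ as $r\to\infty$. Golomb and Welch \cite{GW} used this connection to exclude tilings by very large Lee spheres, and they proposed the following.

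\begin{conjecture}\label{conj:GW}
If $n\ge3$ and $r\ge2$, then no packing by $S(n,r)$ covers all of $\Z^n$.
\end{conjecture}

The history of the problem is surveyed in \cite{HK}. Leung and Zhou \cite{LZ} settled the lattice case for $r=2$, and Chen, Huang and Luo \cite{CHL} have recently given a proof of the whole conjecture. Thus $\delta(n,r)<1$ in this range, and the remaining question is how dense a packing by Lee spheres can be. For fixed $r$, see Xiao and Zhou \cite{XZ}. In this paper we consider large radii, where the problem began. The best upper bound known to us there dates from the 1940s.

\begin{result}[Rankin \cite{Rankin}; see \cite{SSSZ,Sch}]\label{res:rankin}
$\delta_T(O_n)\le 2^{-(0.428\ldots+o(1))n}$.
\end{result}

The Euclidean ball has fared much better. Kabatiansky and Levenshtein \cite{KL} obtained the exponent $0.599\ldots$. It was conjectured in \cite{ACHLT} that the linear program of Cohn and Elkies \cite{CE} gives exactly $(\sqrt{e/2\pi}+o(1))^n=2^{-(0.6044\ldots+o(1))n}$, and this was established in \cite{OAI}. These arguments rely on rotational symmetry. Applying them to the ball inscribed in $O_n$, as in \cite{FFV}, loses a factor $(2e/\pi+o(1))^{n/2}$ and does not improve Result \ref{res:rankin}. Sah, Sawhney, Stoner and Zhao \cite{SSSZ} improved the classical exponents for $\ell_p$-balls when $p$ is larger than about $1.5$, but not for $p=1$.

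Our main result is the following. Put
\[\beta=\frac{\sqrt2\,e}{\pi^{3/2}}=0.6903\ldots=2^{-0.5345\ldots}.\]

\begin{theorem}\label{th:main}
For every $\varepsilon>0$, all sufficiently large $n$ and all $r\ge1$,
\[\delta_T(O_n)\le(\beta+\varepsilon)^n\qquad\text{and}\qquad
\delta(n,r)\le(\beta+\varepsilon)^n\Big(1+\frac{n^2}{12r^2}\Big)^n.\]
\end{theorem}

The proof uses no symmetry of $O_n$. Call a norm on $\R^n$ an \emph{$L_1$-norm} if
\begin{equation}\label{eq:L1}
\|x\|=\int|\langle x,u\rangle|\,d\mu(u)
\end{equation}
for a finite Borel measure $\mu$ on the unit sphere. These are the norms of the $n$-dimensional subspaces of $L_1$. They include the $\ell_p$-norms for $1\le p\le2$. Throughout, $Z$ is a standard Gaussian vector in $\R^n$. We deduce Theorem \ref{th:main} from the next statement.

\begin{theorem}\label{th:general}
For every $\varepsilon>0$ there is an $n_0$ with the following property. Let $n\ge n_0$, let $\|\cdot\|$ be an $L_1$-norm on $\R^n$, and suppose that distinct points of $C\subset\R^n$ are at distance at least $d>0$ in this norm. Then
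\[\dens(C)\le\left(\Big(\frac1\pi+\varepsilon\Big)\frac{\E\|Z\|}{d}\right)^n.\]
\end{theorem}

For $1\le p\le2$ let $m_p=2^{p/2}\Gamma(\frac{p+1}2)/\sqrt\pi$ be the $p$-th absolute moment of a standard normal variable, and put
\[\beta_p=\frac1\pi\,\Gamma\Big(1+\frac1p\Big)(e\,p\,m_p)^{1/p}.\]
Then $\beta_1=\beta$, $\beta_{3/2}=0.663\ldots$ and $\beta_2=\sqrt{e/2\pi}=0.6577\ldots$.

\begin{corollary}\label{cor:Lp}
Let $1\le p\le2$ and let $K$ be the unit ball of an $n$-dimensional subspace of $L_p$. Then $\delta_T(K)\le(\beta_p+o(1))^n$, uniformly in $p$ and $K$. Moreover, an $n$-dimensional simplex has translative packing density at most $(\beta/2+o(1))^n=2^{-(1.5345\ldots+o(1))n}$.
\end{corollary}

The case $p=2$ is the bound of \cite{OAI}, and only its proof is new here. It shows that lowering the constant $1/\pi$ in Theorem \ref{th:general} would mean passing the limit of the Cohn--Elkies program for Euclidean balls. To our knowledge the bounds for $1\le p<2$ are new. The previous exponent for the simplex was $1.428\ldots$; see \cite{Sch}.

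There is also a consequence in graph theory. The number $|S(n,r)|$ is the \emph{abelian Cayley Moore bound} \cite{DF}. It is an upper bound for the order of an abelian Cayley graph with $n$ generators and diameter $r$. It is also a lower bound for the order when the generators satisfy no relation of length at most $2r$. In the second role it is exponentially far from the truth.

\begin{corollary}\label{cor:cayley}
Let $n$ be sufficiently large and $r\ge4n$. Let $g_1,\dots,g_n$ be elements of a finite abelian group $G$ such that $\sum_i x_ig_i\ne0$ whenever $x\in\Z^n$ and $0<\|x\|_1\le2r$. Then $|G|\ge1.44^n\,|S(n,r)|$.
\end{corollary}

Several ideas in the proof come from elsewhere. Bounding the size of a code by decoding quantum states with the ``pretty good measurement'' \cite{HW} is due to Alrabiah and Guruswami \cite{AG}, who treated binary codes. Proposition \ref{prop:diag} is the usual strong converse argument for quantum channels \cite{Winter}. Interlacing parameters like those in Lemma \ref{lm:choice} occur in the bounds for spherical codes in \cite{OAI}. What we add is a family of Gaussian operators that reaches the constant $1/\pi$ while controlling \emph{every} Fourier coefficient of the decoding error. This control is what replaces rotational symmetry. No result from these four papers is used below.

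Section \ref{sec:pre} collects the facts we need about operators and about subspaces of $L_p$. The theorems and corollaries are proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}
Hilbert spaces are complex and separable. We write $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\mathrm{op}}$ for the Hilbert--Schmidt and operator norms, and $|x|$ for the Euclidean length of a vector. For a bounded operator $W$ and a positive trace class operator $X$, put
\[\Phi_W(X)=\tr\big(W^*X^{1/2}WX^{1/2}\big)=\big\|X^{1/4}WX^{1/4}\big\|_{\HS}^2.\]
The Wigner--Yanase--Lieb theorem \cite[Theorem 1]{Lieb} says that, for every matrix $W$, the function $\Phi_W$ is concave on positive semidefinite matrices. We use it in the following form.

\begin{lemma}\label{lm:lieb}
Let $X_y$, $y\in\R^n$, be positive trace class operators that depend continuously on $y$ in trace norm, with $\int\tr X_y\,dy<\infty$. Then
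\[\int\Phi_W(X_y)\,dy\le\Phi_W\Big(\int X_y\,dy\Big).\]
\end{lemma}
\begin{proof}
The Powers--St{\o}rmer inequality \cite{PS} states that $\|X^{1/2}-Y^{1/2}\|_{\HS}^2\le\tr|X-Y|$ for positive $X,Y$. Hence $\Phi_W$ is continuous in trace norm. Compressing to finite-dimensional subspaces shows that it is concave on all positive trace class operators. It is also homogeneous of degree $1$. Now apply Jensen's inequality to $X_y/\tr X_y$ and the finite measure $(\tr X_y)\,dy$.
\end{proof}

For $z\ge1/4$ define
\begin{equation}\label{eq:g}
g(z)=\int_{\sqrt z-1/2}^{\sqrt z+1/2}(1+\log x)\,dx.
\end{equation}
Then $g(1/4)=0$, and $g(z)\le1+\log\sqrt z$ because the logarithm is concave. Moreover $g$ is concave, since
\[g'(z)=\frac1{2\sqrt z}\log\frac{\sqrt z+1/2}{\sqrt z-1/2}=\frac12\int_{-1/2}^{1/2}\frac{dy}{z-y^2}\]
is decreasing.

Call a real symmetric $k\times k$ matrix $A$ \emph{admissible} if its eigenvalues $a_1,\dots,a_k$ all exceed $1/4$. In that case put $H(A)=\sum_j g(a_j)$. Let $\gamma_A$ be the density of the centered Gaussian distribution with covariance $A$, and let $T_A$ be the operator on $L^2(\R^k)$ with kernel
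\[T_A(q,q')=\gamma_A\Big(\frac{q+q'}2\Big)\,e^{-|q-q'|^2/2}.\]
For $b\in\R^k$ let $W_b$ be multiplication by $e^{i\langle b,q\rangle}$, and let $U_b$ be the translation $(U_bf)(q)=f(q-b)$.

\begin{lemma}\label{lm:gauss}
Let $A$ be admissible and $b,w\in\R^k$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} $T_A$ is positive and has trace $1$. Its eigenvalues form a probability distribution with entropy $H(A)$.
\item\label{it:b} $\tr(W_b^*U_wT_AU_w^*)=\exp\big(-i\langle b,w\rangle-\frac12\langle b,Ab\rangle\big)$.
\item\label{it:c} $\Phi_{W_b}(T_A)=\exp\big(-\langle b,(A-\sqrt{A^2-A/4}\,)b\rangle\big)$.
\item\label{it:d} If $x$ is a standard normal variable, then $\E\,U_{xw}T_AU_{xw}^*=T_{A+ww^{\mathsf T}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
After a rotation of $\R^k$, the operator $T_A$ is a tensor product. So for \ref{it:a} and \ref{it:c} we may take $k=1$ and $A=\nu^2$ with $\nu>1/2$. Mehler's formula for the orthonormal Hermite functions $h_m$ says that, for $0<t<1$,
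\[\sum_{m\ge0}t^mh_m(Q)h_m(Q')=\frac{\exp\left(-\frac{1-t}{1+t}\frac{(Q+Q')^2}4-\frac{1+t}{1-t}\frac{(Q-Q')^2}4\right)}{\sqrt{\pi(1-t^2)}}.\]
Choose $t$ with $(1+t)/(1-t)=2\nu$ and substitute $q=\sqrt\nu\,Q$. Then $T_A$ becomes $1-t$ times the operator with this kernel, so its eigenvalues are $(1-t)t^m$. This geometric distribution has mean $\nu-\frac12$ and entropy
\[(\nu+\tfrac12)\log(\nu+\tfrac12)-(\nu-\tfrac12)\log(\nu-\tfrac12)=g(\nu^2).\]
This proves \ref{it:a}.

The kernel $K$ of $T_A^{1/2}$ is given, up to a constant factor, by Mehler's formula with $\sqrt t$ in place of $t$. Hence $K^2$ is a centered Gaussian probability density, under which $Q-Q'$ has variance
\[\frac{1-\sqrt t}{1+\sqrt t}=2\nu-2\sqrt{\nu^2-1/4}.\]
So $q-q'$ has variance $2(A-\sqrt{A^2-A/4})$. Since
\[\Phi_{W_b}(T_A)=\iint K(q,q')^2e^{ib(q'-q)}\,dq\,dq',\]
we obtain \ref{it:c}.

Finally, $U_wT_AU_w^*$ has kernel $\gamma_A(\frac{q+q'}2-w)e^{-|q-q'|^2/2}$. Integrating against $e^{-i\langle b,q\rangle}$ along the diagonal gives \ref{it:b}. Replacing $w$ by $xw$ and averaging gives \ref{it:d}.
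\end{proof}

The following known facts are needed only for Corollary \ref{cor:Lp}. The first assertion is from \cite{BDK}, the representation is due to Lewis \cite{Lewis}, and the volume estimate is due to Ball \cite{Ball}; see \cite{LYZ} for general measures.

\begin{lemma}\label{lm:Lp}
Let $1\le p\le2$. The norm of an $n$-dimensional subspace of $L_p$ is an $L_1$-norm. In suitable linear coordinates it satisfies $\|x\|^p=\int|\langle x,u\rangle|^p\,d\lambda(u)$, where $\lambda$ is a measure on the unit sphere with $\int uu^{\mathsf T}d\lambda=I$. In these coordinates its unit ball has volume at most $(2\Gamma(1+1/p))^n/\Gamma(1+n/p)$.
\end{lemma}

\section{Proof of the main result}\label{sec:main}
The plan is as follows. To a finite set $C\subset\R^n$ we attach a random pair $(c,c')\in C\times C$. Proposition \ref{prop:char} shows that $c-c'$ is at least as concentrated as a certain Gaussian vector, when both are tested against any character. For an $L_1$-norm this bounds $\E\|c-c'\|$, so a large minimum distance forces $c=c'$ with probability bounded away from $0$. Proposition \ref{prop:diag} shows that this can happen only if $C$ is sparse. Lemma \ref{lm:choice} then optimizes the parameters.

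Fix an admissible $k\times k$ matrix $A$ and a vector $w\in\R^k$. They will not depend on $n$. Put
\begin{gather*}
M=A+ww^{\mathsf T},\qquad \Delta=H(M)-H(A),\\
\tau=1-\big\langle w,(M^2-M/4)^{-1/2}w\big\rangle.
\end{gather*}
Let $\HH=L^2(\R^k)^{\otimes n}$, and let $\gamma$ be the standard Gaussian density on $\R^n$. For $x\in\R^n$ define
\[\rho_x=\bigotimes_{i=1}^nU_{x_iw}T_AU_{x_iw}^*,\qquad
\sigma=\int\gamma(x)\rho_x\,dx=T_M^{\otimes n},\]
where the last equality is Lemma \ref{lm:gauss}\ref{it:d}.

Let $C\subset\R^n$ have $N$ points, $1\le N<\infty$. For $y\in\R^n$ and $c\in C$ put
\[B_c=\Big(\frac{\gamma(c+y)}N\,\rho_{c+y}\Big)^{1/2},\]
and let $B:\HH^C\to\HH$ be the operator $(f_c)_{c\in C}\mapsto\sum_cB_cf_c$. These operators depend on $y$. Put $X_y=BB^*$ and $Y_y=B^*B$. Since
\begin{equation}\label{eq:average}
\int\frac1N\sum_{c\in C}F(c+y)\,dy=\int F(x)\,dx
\end{equation}
for every integrable $F$, we have $\int X_y\,dy=\sigma$.

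View $Y_y^{1/2}$ as a block matrix indexed by $C\times C$, and define
\[P(c,c')=\int\big\|(Y_y^{1/2})_{cc'}\big\|_{\HS}^2\,dy.\]
The function $P$ is symmetric and has total mass $\int\tr Y_y\,dy=\tr\sigma=1$. From now on, $(c,c')$ is a random pair with distribution $P$.

We will twice use the polar decomposition $B=VY_y^{1/2}$, in which $V:\HH^C\to\HH$ is a partial isometry. It satisfies
\begin{equation}\label{eq:polar}
B=X_y^{1/4}\,V\,Y_y^{1/4}\qquad\text{and}\qquad Y_y^{1/2}=V^*B.
\end{equation}

\begin{proposition}\label{prop:char}
For every $\xi\in\R^n$ we have $\E\cos\langle\xi,c-c'\rangle\ge e^{-\tau|\xi|^2}$.
\end{proposition}
\begin{proof}
Let $D_y$ be the operator on $\HH^C$ that multiplies the component with index $c$ by $e^{i\langle\xi,c+y\rangle}$. Expanding the trace in blocks and using the symmetry of $P$, we find
\begin{equation}\label{eq:cos}
\int\Phi_{D_y}(Y_y)\,dy=\E\cos\langle\xi,c-c'\rangle.
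\end{equation}
Let $W$ be any bounded operator on $\HH$. By \eqref{eq:polar} and the Cauchy--Schwarz inequality,
\begin{align*}
|\tr(W^*BD_yB^*)|
&=\big|\tr\big(X_y^{1/4}W^*X_y^{1/4}\cdot V\,Y_y^{1/4}D_yY_y^{1/4}\,V^*\big)\big|\\
&\le\Phi_W(X_y)^{1/2}\,\Phi_{D_y}(Y_y)^{1/2}.
\end{align*}
By \eqref{eq:average}, $\int BD_yB^*\,dy=\int\gamma(x)e^{i\langle\xi,x\rangle}\rho_x\,dx$. We integrate the last inequality over $y$ and apply Cauchy--Schwarz, Lemma \ref{lm:lieb} and \eqref{eq:cos}. This gives
\begin{equation}\label{eq:key}
\Big|\int\gamma(x)e^{i\langle\xi,x\rangle}\tr(W^*\rho_x)\,dx\Big|^2
\le\Phi_W(\sigma)\;\E\cos\langle\xi,c-c'\rangle.
\end{equation}

Now take $W=\bigotimes_iW_{\xi_ib}$ with $b\in\R^k$. By Lemma \ref{lm:gauss}\ref{it:b}, the left-hand side of \eqref{eq:key} is
\[e^{-|\xi|^2\left((1-\langle b,w\rangle)^2+\langle b,Ab\rangle\right)}
=e^{-|\xi|^2\left(1-2\langle b,w\rangle+\langle b,Mb\rangle\right)}.\]
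Put $J=\sqrt{M^2-M/4}$. By Lemma \ref{lm:gauss}\ref{it:c}, $\Phi_W(\sigma)=e^{-|\xi|^2\langle b,(M-J)b\rangle}$. Therefore
\[\E\cos\langle\xi,c-c'\rangle\ge e^{-|\xi|^2\left(1-2\langle b,w\rangle+\langle b,Jb\rangle\right)}.\]
The choice $b=J^{-1}w$ completes the proof.
\end{proof}

Next we bound the probability that $c=c'$. Let $C^+$ be the set of points within Euclidean distance $\sqrt{2n}$ of $C$.

\begin{proposition}\label{prop:diag}
Let $0<\eta<1/2$. There is a sequence $\kappa_n\to0$, depending only on $A$, $w$ and $\eta$, such that
\[\Pr(c=c')^{1/2}\le\left(\frac{\vol(C^+)}N\Big(\frac{e^{\Delta+3\eta}}{\sqrt{2\pi e}}\Big)^n\right)^{1/2}+\kappa_n.\]
\end{proposition}
\begin{proof}
We use three truncations.
\begin{itemize}
\item Let $\Omega=\{x\in\R^n:(1-2\eta)n\le|x|^2\le2n\}$. On $\Omega$ we have $\gamma(x)\le(2\pi e)^{-n/2}e^{\eta n}$.
\item Let $\Pi$ be the spectral projection of $\sigma$ for the eigenvalues that are at least $e^{-n(H(M)+\eta)}$. As $\tr\sigma=1$, we have $\rank\Pi\le e^{n(H(M)+\eta)}$.
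\item Let $Q_x$ be the spectral projection of $\rho_x$ for the eigenvalues that are at most $e^{-n(H(A)-\eta)}$.
\end{itemize}
Put
\[p_1=\int_{\R^n\setminus\Omega}\gamma,\qquad p_2=\tr\sigma(I-\Pi),\qquad p_3=\tr\rho_x(I-Q_x).\]
The number $p_3$ does not depend on $x$. By Lemma \ref{lm:gauss}\ref{it:a}, the eigenvalues of $\sigma$ are the probabilities of the outcomes of $n$ independent samples from a fixed distribution of entropy $H(M)$. The same holds for $\rho_x$ with $H(A)$. So $p_1$, $p_2$ and $p_3$ tend to $0$ by the weak law of large numbers. Set $\kappa_n=\sqrt{p_1}+\sqrt{p_2}+\sqrt{p_3}$.

Write $\chi_c$ for the indicator of the condition $c+y\in\Omega$, and put $B_c'=\chi_c\Pi B_cQ_{c+y}$. Then
\[B_c-B_c'=(1-\chi_c)B_c+\chi_c(I-\Pi)B_c+\chi_c\Pi B_c(I-Q_{c+y}).\]
By \eqref{eq:average} and the triangle inequality,
\begin{equation}\label{eq:error}
\Big(\int\sum_{c\in C}\|B_c-B_c'\|_{\HS}^2\,dy\Big)^{1/2}\le\kappa_n.
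\end{equation}

Fix $y$, and let $V_c:\HH\to\HH$ be the restriction of $V$ to the component with index $c$. Then $\sum_cV_cV_c^*=VV^*\le I$, and $(Y_y^{1/2})_{cc}=V_c^*B_c$ by \eqref{eq:polar}. We have $\sum_c\|V_c^*\Pi\|_{\HS}^2\le\rank\Pi$, and so
\[\sum_c\|V_c^*B_c'\|_{\HS}^2\le\rank\Pi\cdot\max_c\,\chi_c\|B_cQ_{c+y}\|_{\mathrm{op}}^2\le\Lambda,\]
where
\[\Lambda=\frac1N\Big(\frac{e^{\Delta+3\eta}}{\sqrt{2\pi e}}\Big)^n.\]
All the $B_c'$ vanish unless $-y\in C^+$. Since $\|V_c\|_{\mathrm{op}}\le1$, it follows that
\[\Big(\sum_c\|(Y_y^{1/2})_{cc}\|_{\HS}^2\Big)^{1/2}
\le\sqrt\Lambda\,\mathbf 1_{C^+}(-y)+\Big(\sum_c\|B_c-B_c'\|_{\HS}^2\Big)^{1/2}.\]
The norm of the left-hand side in $L^2(dy)$ is $\Pr(c=c')^{1/2}$. The proposition now follows from \eqref{eq:error}.
\end{proof}

The final bound will depend on $A$ and $w$ only through $\tau e^{2\Delta}$. To make this quantity small, we let the eigenvalues of $A$ and $M$ alternate along a long and fine arithmetic progression.

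\begin{lemma}\label{lm:choice}
For every $\eta>0$ there are $k$, an admissible $A$ and $w\in\R^k$ such that $\tau>0$ and $\tau e^{2\Delta}\le(1+\eta)\,e/\pi$.
\end{lemma}
\begin{proof}
Let $h>0$, and put $a_j=\frac14+(2j-1)h$ and $a_j'=a_j+h$ for $j\ge1$. In the partial fraction expansion
\[\prod_{j=1}^k\frac{a_j'-u}{a_j-u}=1+\sum_{j=1}^k\frac{s_j}{a_j-u}\]
the coefficients are
\[s_j=h\prod_{i\le k,\ i\ne j}\frac{a_i'-a_j}{a_i-a_j}>0.\]
Take $A=\operatorname{diag}(a_1,\dots,a_k)$ and $w_j=\sqrt{s_j}$. The right-hand side of the expansion is then
\[1+\langle w,(A-u)^{-1}w\rangle=\frac{\det(M-u)}{\det(A-u)}.\]
Hence $M$ has eigenvalues $a_1',\dots,a_k'$. For $u\le1/4$, the Sherman--Morrison formula gives
\[1-\langle w,(M-u)^{-1}w\rangle=\frac1{1+\langle w,(A-u)^{-1}w\rangle}=\prod_{j=1}^k\frac{a_j-u}{a_j'-u}=:\Psi(u).\]
For $z>1/4$ we have
\[\frac1{\sqrt{z^2-z/4}}=\frac2\pi\int_0^{\pi/2}\frac{d\theta}{z-\frac14\sin^2\theta}.\]
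Applying this identity to the matrix $M$, we obtain
\[\tau=\frac2\pi\int_0^{\pi/2}\Psi\big(\tfrac14\sin^2\theta\big)\,d\theta>0.\]

The function $x\mapsto x/(x+h)$ is increasing, so
\[\frac{a_j-u}{a_j'-u}\le\frac{a_j'-u}{a_{j+1}-u}.\]
For $u=\frac14\sin^2\theta$ this gives
\[\Psi(u)^2\le\prod_{j=1}^k\frac{a_j-u}{a_{j+1}-u}=\frac{a_1-u}{a_{k+1}-u}\le\frac{h+\frac14\cos^2\theta}{2kh}.\]
Thus $\Psi(u)\le(\sqrt h+\frac12\cos\theta)/\sqrt{2kh}$, and
\begin{equation}\label{eq:tau}
\tau\le\frac{1/\pi+\sqrt h}{\sqrt{2kh}}.
\end{equation}

On the other hand, the concavity of $g$ gives
\[g(a_j')-g(a_j)\le\tfrac12\big(g(a_j')-g(a_j'-2h)\big).\]
The sum of the right-hand sides telescopes, and $g(a_1'-2h)=g(1/4)=0$. So $2\Delta\le g(a_k')$, and
\begin{equation}\label{eq:Delta}
e^{2\Delta}\le e\sqrt{2kh+1/4}.
\end{equation}
By \eqref{eq:tau} and \eqref{eq:Delta},
\[\tau e^{2\Delta}\le e\Big(\frac1\pi+\sqrt h\Big)\sqrt{1+\frac1{8kh}}.\]
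Choose first $h$ small and then $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Choose $0<\eta<1/2$ with $(1+\eta)^{3/2}e^{3\eta}/\pi<1/\pi+\varepsilon$, and take $A$ and $w$ from Lemma \ref{lm:choice}. The assertion is invariant under a simultaneous dilation of $C$ and $d$. So we may assume that
\begin{equation}\label{eq:scale}
d=(1+\eta)\sqrt{2\tau}\,\E\|Z\|.
\end{equation}
Apply the construction above to $C_R=C\cap[-R,R]^n$, where $R$ is so large that this finite set is nonempty.

For real $t$ we have $|t|=\frac1\pi\int_\R(1-\cos st)s^{-2}\,ds$. For a unit vector $u$, Proposition \ref{prop:char} gives
\[\E\cos\big(s\langle u,c-c'\rangle\big)\ge e^{-\tau s^2}=\E\cos\big(s\sqrt{2\tau}\langle u,Z\rangle\big).\]
Hence $\E|\langle u,c-c'\rangle|\le\sqrt{2\tau}\,\E|\langle u,Z\rangle|$. Integrating against the measure $\mu$ in \eqref{eq:L1}, we get
\[d\,\Pr(c\ne c')\le\E\|c-c'\|\le\sqrt{2\tau}\,\E\|Z\|=\frac d{1+\eta}.\]
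So $\Pr(c=c')\ge\alpha$, where $\alpha=\eta/(1+\eta)$.

Let $n$ be so large that $\kappa_n\le\sqrt\alpha/2$. By Proposition \ref{prop:diag},
\[|C_R|\le\frac4\alpha\,\big(2R+2\sqrt{2n}\big)^n\Big(\frac{e^{\Delta+3\eta}}{\sqrt{2\pi e}}\Big)^n.\]
Let $R\to\infty$, and use \eqref{eq:scale} and Lemma \ref{lm:choice}. We obtain
\begin{align*}
\dens(C)&\le\frac4\alpha\left((1+\eta)e^{3\eta}\sqrt{\frac{\tau e^{2\Delta}}{\pi e}}\;\frac{\E\|Z\|}d\right)^n\\
&\le\frac4\alpha\left(\frac{(1+\eta)^{3/2}e^{3\eta}}\pi\;\frac{\E\|Z\|}d\right)^n.
\end{align*}
For large $n$ the factor $4/\alpha$ is absorbed by our choice of $\eta$. Both requirements on $n$ depend only on $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $\E\|Z\|_1=n\sqrt{2/\pi}$. By Theorem \ref{th:general}, for large $n$ and every real $r>0$, a set $C$ with minimum $\ell_1$-distance at least $2r$ satisfies
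\begin{equation}\label{eq:centres}
\dens(C)\le(\beta+\varepsilon)^n\Big(\frac n{2er}\Big)^n.
\end{equation}
Take $r=1$ and multiply by $\vol(O_n)=2^n/n!\le(2e/n)^n$. This gives the bound for $\delta_T(O_n)$.

For Lee spheres put $s=n/r$. Since $x\coth x\le1+x^2/3$, we have
\[|S(n,r)|\le e^{sr}\sum_{x\in\Z^n}e^{-s\|x\|_1}=e^n\coth^n\frac s2
\le\Big(\frac{2er}n\Big)^n\Big(1+\frac{n^2}{12r^2}\Big)^n.\]
Multiplying by \eqref{eq:centres} gives the bound for $\delta(n,r)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
Use the coordinates of Lemma \ref{lm:Lp}. The measure $\lambda$ has total mass $n$, so $\E\|Z\|\le(\E\|Z\|^p)^{1/p}=(nm_p)^{1/p}$. Since $\Gamma(1+x)\ge(x/e)^x$, we also have
\[\vol(K)^{1/n}\le2\,\Gamma(1+1/p)\,(ep/n)^{1/p}.\]
Theorem \ref{th:general} with $d=2$ gives the first assertion.

Let $\Sigma$ be the convex hull of the standard basis of $\R^{n+1}$. Its difference body is $\Sigma-\Sigma=\{x:\sum_ix_i=0,\ \|x\|_1\le2\}$. Hence $K=\frac12(\Sigma-\Sigma)$ is the unit ball of an $n$-dimensional subspace of $L_1$. A set of translation vectors gives a packing by $\Sigma$ exactly when it gives a packing by $K$. Moreover $\vol(K)=2^{-n}\binom{2n}n\vol(\Sigma)$ by \cite{RS}. So $\delta_T(\Sigma)=2^n\binom{2n}n^{-1}\delta_T(K)\le(\beta/2+o(1))^n$. All simplices are affinely equivalent, which completes the proof.
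\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cayley}]
The kernel of $x\mapsto\sum_ix_ig_i$ is a sublattice of $\Z^n$ with index at most $|G|$ and minimum distance at least $2r+1$. Hence $|S(n,r)|/|G|\le\delta(n,r)$. Now apply Theorem \ref{th:main}, noting that $\beta(1+1/192)<1/1.44$.
\end{proof}

\begin{remark}
We have not determined the exponential rate of $\delta_T(O_n)$. The known lower bounds are of the form $(1/2+o(1))^n$; see \cite{Sch}. Nor do we claim that $\beta$ is the limit of the method, since operators that are not Gaussian may suit the $\ell_1$-norm better. The bound for $\delta(n,r)$ is exponentially small when $r\ge0.44n$, but it gives nothing for fixed $r$. In particular, we do not know whether $\limsup_{n\to\infty}\delta(n,2)$, which is at least $2/3$ by \cite{XZ}, is smaller than $1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACHLT}
N.~Afkhami-Jeddi, H.~Cohn, T.~Hartman, D.~de~Laat and A.~Tajdini.
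High-dimensional sphere packing and the modular bootstrap.
{\em J. High Energy Phys.}, 2020(12):066, 2020.

\bibitem{AG}
O.~Alrabiah and V.~Guruswami.
Binary code rate bounds via classical--quantum channels.
Preprint, 2026.

\bibitem{Ball}
K.~Ball.
Volume ratios and a reverse isoperimetric inequality.
{\em J. London Math. Soc.}, 44:351--359, 1991.

\bibitem{BDK}
J.~Bretagnolle, D.~Dacunha-Castelle and J.-L.~Krivine.
Lois stables et espaces $L^p$.
{\em Ann. Inst. H. Poincar\'e Sect. B}, 2:231--259, 1966.

\bibitem{CHL}
B.~Chen, J.~Huang and G.~Luo.
The Golomb--Welch conjecture for arbitrary centre sets.
arXiv:2610.34291, 2026.

\bibitem{CE}
H.~Cohn and N.~Elkies.
New upper bounds on sphere packings I.
{\em Ann. of Math.}, 157:689--714, 2003.

\bibitem{DF}
R.~Dougherty and V.~Faber.
The degree-diameter problem for several varieties of Cayley graphs I: The abelian case.
{\em SIAM J. Discrete Math.}, 17:478--519, 2004.

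\bibitem{FFV}
G.~Fejes T\'oth, F.~Fodor and V.~V\'igh.
The packing density of the $n$-dimensional cross-polytope.
arXiv:1503.04571, 2015.

\bibitem{GW}
S.~W. Golomb and L.~R. Welch.
Perfect codes in the Lee metric and the packing of polyominoes.
{\em SIAM J. Appl. Math.}, 18:302--317, 1970.

\bibitem{HW}
P.~Hausladen and W.~K. Wootters.
A `pretty good' measurement for distinguishing quantum states.
{\em J. Modern Opt.}, 41:2385--2390, 1994.

\bibitem{HK}
P.~Horak and D.~Kim.
50 years of the Golomb--Welch conjecture.
{\em IEEE Trans. Inform. Theory}, 64:3048--3061, 2018.

\bibitem{KL}
G.~A. Kabatiansky and V.~I. Levenshtein.
On bounds for packings on a sphere and in space.
{\em Problems Inform. Transmission}, 14:1--17, 1978.

\bibitem{LZ}
K.~H. Leung and Y.~Zhou.
No lattice tiling of $\Z^n$ by Lee sphere of radius 2.
{\em J. Combin. Theory Ser. A}, 171:105157, 2020.

\bibitem{Lewis}
D.~R. Lewis.
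Finite dimensional subspaces of $L_p$.
{\em Studia Math.}, 63:207--212, 1978.

\bibitem{Lieb}
E.~H. Lieb.
Convex trace functions and the Wigner--Yanase--Dyson conjecture.
{\em Adv. Math.}, 11:267--288, 1973.

\bibitem{LYZ}
E.~Lutwak, D.~Yang and G.~Zhang.
Volume inequalities for subspaces of $L_p$.
{\em J. Differential Geom.}, 68:159--184, 2004.

\bibitem{OAI}
OpenAI.
Ten advances in mathematics and theoretical computer science (chapters on sphere packing and on binary and spherical codes).
Preprint, 2026.

\bibitem{PS}
R.~T. Powers and E.~St{\o}rmer.
Free states of the canonical anticommutation relations.
{\em Comm. Math. Phys.}, 16:1--33, 1970.

\bibitem{Rankin}
R.~A. Rankin.
On sums of powers of linear forms I, II.
{\em Ann. of Math.}, 50:691--704, 1949; III, {\em Nederl. Akad. Wetensch. Proc.}, 51:846--853, 1948.

\bibitem{RS}
C.~A. Rogers and G.~C. Shephard.
The difference body of a convex body.
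{\em Arch. Math.}, 8:220--233, 1957.

\bibitem{SSSZ}
A.~Sah, M.~Sawhney, D.~Stoner and Y.~Zhao.
Exponential improvements for superball packing upper bounds.
{\em Adv. Math.}, 365:107056, 2020.

\bibitem{Sch}
C.~Schildkraut.
Lower bounds for sphere packing in arbitrary norms.
arXiv:2406.07479, 2024.

\bibitem{Winter}
A.~Winter.
Coding theorem and strong converse for quantum channels.
{\em IEEE Trans. Inform. Theory}, 45:2481--2485, 1999.

\bibitem{XZ}
A.~Xiao and Y.~Zhou.
On the packing density of Lee spheres.
{\em Des. Codes Cryptogr.}, 92, 2024.

\end{thebibliography}
\end{document}
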